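# Merging Learners: Resolution without Restarts on Formulas of Bounded Width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that pool resolution and regWRTI, the proof systems that model clause learning without restarts, polynomially simulate general resolution on CNF formulas of any fixed width. No variable or clause is added to the formula. We treat the steps of many derivations as interactive realizers acting on a common state of knowledge, and we show that their merge can be evaluated at a single node of a backtracking search.

## 1. Introduction

A clause learning algorithm searches for a satisfying assignment by guessing values. When a guess fails it backtracks, and it keeps the clauses it has learned from the failure. Practical algorithms also *restart*, dropping all their guesses at once. With restarts and the right choices, clause learning polynomially simulates resolution [Pipatsrisawat and Darwiche 2011; Atserias et al. 2011]. Whether restarts are needed is a question that goes back to Beame et al. [2004].

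Two proof systems were introduced to make the question precise: *pool resolution* [Van Gelder 2005] and *regWRTI* [Buss et al. 2008]. It is a long-standing open problem whether either of them polynomially simulates resolution; see [Bonet et al. 2014; Buss and Kołodziejczyk 2014; Buss and Nordström 2021]. The known general simulations first add new variables to the formula. Without this preprocessing we know of no polynomial or quasi-polynomial simulation, even for 3-CNFs.

We settle the problem for formulas of bounded width. If a CNF with at most $w$ literals per clause has a resolution refutation of size $S$, then it has regWRTI and pool refutations of size $S^{O(w^6)}$. This is polynomial for each fixed $w$, and quasi-polynomial for polylogarithmic $w$. We do not settle the case of unbounded width. As in the systems just named, our search may go on branching after it has falsified a clause.

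The difficulty is that a guess stays in force until its whole subtree has been explored, and during that time one cannot resolve on the guessed variable. Suppose, however, that $d$ variables are *idle*, meaning that the derivation we want to learn does not mention them. By branching on them below a falsified clause we obtain $2^d$ successive places, and at each we can learn one more line. So $\log S$ idle variables would be enough. The earlier simulations add such variables. We have to produce them from the formula itself.

The terminology we use comes from Berardi and de'Liguoro [2010]. They interpret a classical proof as a learner whose state of knowledge only grows, although its guesses may be withdrawn. Each subproof gives a *realizer*, which inspects the state and proposes new facts. Realizers are combined by a *merge*, which keeps all of them active on one state instead of running them in sequence.

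For us the facts are clauses, and the merge saves places. We show that a whole family of realizers can act at one place, even if they work under different assumptions. This matters because a variable can be made idle under any assumption that is known to force its value. From $K$ disjoint clauses we obtain up to $2^{wK}$ subproblems, arranged in at most $wK$ stages, such that the earlier stages give each subproblem $K$ idle variables. Solving the subproblems in sequence would use more places than it yields. After merging them we pay only for the stages. In this way $d$ idle variables yield $2d$, and a constant number of them is enough to start.

Sections 2 and 3 describe the proof systems in terms of states of knowledge. Section 4 treats the merge, Section 5 the doubling of idle variables, and Section 6 the simulation.

## 2. Resolution and trees with lemmas

A *clause* is a set of literals with no complementary pair, written as a disjunction. A *CNF* is a finite set of clauses, and its *width* is the largest size of a clause. A clause *misses* the variables that do not occur in it. Two clauses are *disjoint* if they have no variable in common. Logarithms are in base 2.

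An *assignment* $\rho$ is also a set of literals with no complementary pair, namely those it makes true. It is an assignment *to* $X$ if $\mathrm{var}(\rho)=X$. We write $\neg\rho$ for the clause formed by the negations of its literals. Thus $\rho$ satisfies $C$ if $\rho\cap C\ne\emptyset$, and falsifies $C$ if $C\subseteq\neg\rho$. If $\rho$ does not satisfy $C$ we put $C|_\rho=C\setminus\neg\rho$. The CNF $F|_\rho$ consists of these restrictions for $C\in F$.

**Definition 2.1 (Refutation).** A *refutation of $F$ over $V$* is a sequence of clauses with variables in $V$, called *lines*, which begins with the clauses of $F$ and ends with the empty clause. Every other line $C$ must meet one of two conditions:

1. $C$ contains an earlier line;
2. $C$ misses a variable $x$ such that both $C\vee x$ and $C\vee\neg x$ contain earlier lines.

Up to reordering, an ordinary resolution refutation is a refutation in this sense of the subformula that it uses.

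**Lemma 2.2 (Restriction).** *Let $\Pi$ be a refutation of $F$ over $V$. The clauses $C|_\rho$, for the lines $C$ not satisfied by $\rho$, form a refutation of $F|_\rho$ over $V\setminus\mathrm{var}(\rho)$.*

*Proof.* Only a step on a variable $x$ assigned by $\rho$ changes its form. If, say, $\rho$ makes $x$ false, then the earlier line contained in $C\vee x$ is not satisfied, and its restriction is contained in $C|_\rho$. ∎

We use the tree formulations of the two systems, as in [Buss et al. 2008; Bonet et al. 2014].

**Definition 2.3 (regWRTI and Pool Resolution).** Consider an ordered binary tree labelled by clauses, with the empty clause at the root. Each leaf carries a clause of $F$ or a *lemma*, that is, the label of a node that is earlier in post-order. Each inner node has a pivot variable $x$, and its children carry, in either order, clauses $C_0\not\ni\neg x$ and $C_1\not\ni x$. No pivot is repeated along a branch.

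1. In a *regWRTI refutation* the inner node carries $(C_0\setminus\{x\})\cup(C_1\setminus\{\neg x\})$. Every lemma must come from an *input* subtree, one in which each inner node has a leaf among its children.
2. In a *pool refutation* the inner node carries the same clause if $x\in C_0$ and $\neg x\in C_1$. Otherwise it carries a premise that misses $x$; this is Van Gelder's degenerate inference. All lemmas are allowed.

The *size* is the number of nodes.

## 3. States of knowledge and runs

**Definition 3.1 (States of Knowledge).** A *state* is a finite set of clauses. A clause is *known* in a state if it contains a member of that state.

**Definition 3.2 (Runs).** A *run from $F$* is a finite ordered decision tree. Each inner node queries a variable, its two edges carry the two literals in either order, and no variable is queried twice along a branch. The *branch* of a node is the assignment leading to it.

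Some nodes whose children are both leaves are *marked* with a clause. We traverse the tree depth first from left to right. The state is initially $F$, and a mark is added to it when its node is left. If a node with branch $\rho$ queries $x$ and has the mark $C$, we require that $C\subseteq\neg\rho$, and that $C\vee x$ and $C\vee\neg x$ are known when the node is entered.

A node with branch $\rho$ is *dead* if $\neg\rho$ is known when it is entered. A run is *closed* if all its leaves are dead.

Known clauses remain known, so every descendant of a dead node is dead.

**Lemma 3.3 (Closed Runs).** *A closed run from $F$ can be labelled so as to become a regWRTI refutation of $F$, and also so as to become a pool refutation of $F$.*

*Proof.* Call a clause *available* if it belongs to $F$, or if it labels an earlier node obtained by an ordinary resolution of two leaves. We label the tree along the traversal, maintaining that every known clause contains an available one.

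Each leaf is dead, so it can be given an available clause falsified by its branch. Below a node with mark $C$ and variable $x$, we choose the two labels inside $C\vee x$ and $C\vee\neg x$. If one of them misses $x$, it is contained in $C$. Otherwise their resolvent is contained in $C$, and it becomes available. In both cases the invariant is preserved.

We label the inner nodes by the rule of the system in question, with the queried variable as pivot. By induction from the leaves, every label is falsified by the branch of its node. Hence the side conditions on $C_0,C_1$ hold and the root is empty. Every lemma used is a resolvent of two leaves, so it comes from an input subtree. ∎

**Lemma 3.4 (Grafting).** *Let $R$ be a run from $G$ that uses no variable of the assignment $\sigma$, and let $E\subseteq\neg\sigma$. Suppose that at a leaf with branch $\sigma$ of another run, $C\vee E$ is known for every $C\in G$. Then $R$ can be attached at that leaf, with each mark $D$ replaced by $D\vee E$. Whenever $D$ is known at some point of $R$, the clause $D\vee E$ is known at the corresponding point.*

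*Proof.* By induction along the traversal of $R$. ∎

## 4. Realizers and their merge

A realizer proposes a clause when the clause can be inferred at the present node. We also specify a set $Z$ of variables that may not serve as pivots.

**Definition 4.1 (Realizers and Merge).** The *realizer* of a clause $D$ takes a state $s$, an assignment $\sigma$ and a set of variables $Z$. We put $r_D(s,\sigma,Z)=\{D\}$ if:

1. $D$ is not known in $s$ and is not satisfied by $\sigma$;
2. for some $x\notin\mathrm{var}(D)\cup\mathrm{var}(\sigma)\cup Z$, both $D\vee x$ and $D\vee\neg x$ are known in $s$.

Otherwise $r_D(s,\sigma,Z)=\emptyset$. For a finite set $\mathcal K$ of clauses, the *merge* of their realizers is
$$r_{\mathcal K}(s,\sigma,Z)=\bigcup_{D\in\mathcal K}r_D(s,\sigma,Z).$$

The next lemma evaluates a merge at one node. The variables of $Z$ need not be idle: they only have to be kept away from the pivots of this single step.

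**Lemma 4.2 (Merge Lemma).** *Let a leaf of a run have branch $\sigma$ and state $s$. Let $\mathcal K$ be a set of clauses over $V$, and let $Z\subseteq V\setminus\mathrm{var}(\sigma)$. Suppose that every clause of $\mathcal K$ misses at least $\log|\mathcal K|$ variables of $Z$. Then one can attach at this leaf a subtree of size $O(|V|\cdot|\mathcal K|)$ whose marks are the clauses of $r_{\mathcal K}(s,\sigma,Z)$.*

*Proof.* For each $D\in\mathcal K$ there are at least $|\mathcal K|$ assignments to $Z$ that do not satisfy $D$. Choose one of them, $\gamma_D$, for each $D$, so that all choices are distinct.

Query the variables of $Z$ in a fixed order, continuing only along the paths $\gamma_D$ with $D\in r_{\mathcal K}(s,\sigma,Z)$. Extend each such path by making the remaining literals of $D$ false. Then query the variable $x$ of Definition 4.1, which is still unassigned, and mark that node with $D$. All edges that depart from these paths end in leaves. ∎

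We call this subtree a *sweep with $Z$*. To apply the lemma we need a refutation whose lines miss many variables. We obtain one by a truncated form of the argument on fat clauses of Clegg et al. [1996] and Ben-Sasson and Wigderson [2001].

**Lemma 4.3 (Thin Refutations).** *Let $G$ have width at most $w'$ and a refutation $\Pi$ over $V$ with at most $S_1$ lines, where $S_1\ge2$. Put $a=4\lceil\log S_1\rceil$. Let $c\geq1$ and $|V|\ge10(a+c)+w'$. Then $G$ has a refutation over $V$ with at most $3S_1\binom{a+c}{a}$ lines, each of which misses at least $c$ variables of $V$.*

*Proof.* Let $n=|V|$, and call a line of $\Pi$ *fat* if it has at least $n/2$ literals. We define a recursive procedure on pairs $(M,H)$ of assignments with disjoint domains, starting from $(\emptyset,\emptyset)$. A call begins by writing the lines
$$C|_{M\cup H}\vee\neg M\qquad(C\in G\text{ not satisfied by }M\cup H),\tag{1}$$
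and it ends with the line $\neg M$.

Suppose that $|H|=c$, or that $M\cup H$ satisfies all fat lines. Then the call is *terminal*. It writes the refutation of $G|_{M\cup H}$ given by Lemma 2.2, with $\neg M$ added to each line.

Otherwise choose an unassigned literal $\ell$ that occurs in the largest number of unsatisfied fat lines. First call $(M\cup\{\ell\},H)$. Its lines (1) are weakenings of the present ones, and it ends with $\neg M\vee\neg\ell$. Then call $(M,H\cup\{\neg\ell\})$. Each of its lines (1) follows in one step from a present line (1) and $\neg M\vee\neg\ell$.

As long as $|M|\le a$ and $|H|\le c$, each unsatisfied fat line has at least $n/2-a-c\ge2n/5$ unassigned literals. There are at most $2n$ literals, so $\ell$ satisfies at least a fifth of these lines. Since $(4/5)^aS_1<1$, a call with $|M|=a$ is terminal. Hence there are at most $\binom{a+c}{a}$ terminal calls and at most twice as many calls in all. This gives the bound on the number of lines.

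The lines (1) have at most $w'+a\le n-c$ literals. The further lines of a terminal call either miss the $c$ variables of $H$, or have fewer than $n/2+a\le n-c$ literals. ∎

## 5. The interaction of realizers

We now construct a run that learns the empty clause with the help of a constant number of idle variables. Its leaves need not be dead.

Fix $w\ge2$. Let $K_0$ be the least integer $K\ge2$ such that $2^K\ge8wK(K+1)$, and put $K_i=2^iK_0$. Then $2^{K_0}=O(w\log^2w)$. Since $2^K/(K(K+1))$ is nondecreasing for $K\geq 2$, for all $i$ we have
$$2^{K_i-1}\ \ge\ wK_{i+1}(K_{i+1}+2).\tag{2}$$

Given $w'$ and $S_1\ge2$, and an integer $\lambda\ge w$, put
$$a=4\lceil\log S_1\rceil,\qquad c=\lambda a,\qquad S_2=3S_1\binom{a+c}{a}.$$
Let $L$ be least such that $2^{K_L-1}\ge S_2$, and put $k=\lceil\log S_2\rceil+4wK_L$. From $\binom{a+c}{a}\le(e(1+\lambda))^a$ we see that $\log S_2$ and $K_L$ are $O(a\log\lambda)$. We may therefore take $\lambda=\lambda_0w^2$, with $\lambda_0$ a large absolute constant, and obtain
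$$c\ \ge\ 2wK_L+8k.\tag{3}$$
Finally put
$$q=10(a+c)+w'=O(w^2\log S_1+w').$$

**Assumptions of this section.** The CNF $G$ has width at most $w'$ and a refutation over $V$ with at most $S_1$ lines. It contains $q$ pairwise disjoint nonempty clauses with at most $w$ literals each. The set $U_0$ consists of $K_0$ variables outside $V$.

For $1\le i\le L$ we set aside $K_i$ of the disjoint clauses, using different ones for different $i$. We call them the *seeds of level $i$*, and write $U_i$ for the set of their variables. There are enough clauses because $K_1+\dots+K_L\le2K_L\le q$. The set $U=U_1\cup\dots\cup U_L$ has at most $2wK_L$ elements.

As $|V|\ge q$, Lemma 4.3 gives a refutation $\Pi$ of $G$ with at most $S_2$ lines. By (3), each line misses at least $8k$ variables of $V\setminus U$. Partition $V\setminus U$ at random into $Z_1$ and $Z_2$. By Hoeffding's inequality, a given line misses fewer than $k$ variables of a given part with probability at most $e^{-9k/4}$. Since $2S_2e^{-9k/4}<1$, we can fix a partition such that every line misses at least $k$ variables of each part.

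Write $C^\circ$ for the clause $C$ with its literals on $U$ removed, and let
$$\mathcal K=\{\,C^\circ\vee E:\ C\text{ a line of }\Pi,\ E\text{ a clause over }U\,\}.$$
Then $|\mathcal K|\le S_2\,3^{|U|}\le2^k$. So Lemma 4.2 applies to $\mathcal K$, with either $Z_1$ or $Z_2$, at every branch that assigns only variables of $U_0\cup U$. All sweeps below evaluate the merge $r_{\mathcal K}$.

**Definition 5.1 (The Trees $T_i$).** For $0\le i\le L$, the tree $T_i$ begins with the complete decision tree on $U_i$, in a fixed order of the variables. A leaf of this decision tree is *even* or *odd* according to the number of variables of $U_i$ that it makes true.

1. At an even leaf we attach a sweep with $Z_1$.
2. At an odd leaf we attach a copy of $T_{i+1}$ if $i<L$, and a sweep with $Z_2$ if $i=L$.

The sweeps are constructed in the order of traversal, each for the state at its leaf. Starting from the state $G$, this makes $T_0$ a run from $G$.

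**Definition 5.2 (Contexts).** A *context of level $i$* is an assignment to $U_0\cup\dots\cup U_i$, split into two parts $M$ and $H$. The part $H$ contains all the literals on $U_0$, and exactly $K_i$ literals on $U_i$.

The context is *ready* if $C|_{M\cup H}\vee\neg M$ is known for every $C\in G$ not satisfied by $M\cup H$. A copy of $T_i$ *serves* the context if the branch of its root contains the literals of $M$ on $U_0\cup\dots\cup U_{i-1}$.

The literals of $M$ are assumptions, and they are recorded in the clauses. In a ready context the variables of $H$ are idle, so the branch may give them any values.

**Lemma 5.3 (Contexts Are Refuted).** *Suppose that a context $(M,H)$ of level $i$ is ready when a copy of $T_i$ that serves it is entered. Then $\neg M$ is known when that copy is left.*

*Proof.* In the decision tree on $U_i$ at the top of the copy, exactly $2^{K_i}$ leaves have a branch that contains $M$. List them in the order of traversal. They fall into $2^{K_i-1}$ consecutive *pairs*, whose two members differ only in the last variable of $\mathrm{var}(H)\cap U_i$. Each pair has an even and an odd member. We measure time by these pairs, including the subtrees attached to them, and argue by downward induction on $i$.

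*Case $i=L$.* By Lemma 2.2, the clauses $C^\circ$, for the lines $C$ of $\Pi$ not satisfied by $M\cup H$, form a refutation of $G|_{M\cup H}$ over $V\setminus U$. Let its lines be $D_1,\dots,D_m$, where $m\le S_2$. We claim that $D_t\vee\neg M$ is known after $t$ pairs.

For an initial line this follows from readiness, and for a weakening it follows from the claim for earlier lines. Otherwise $D_t$ is inferred on a variable $x\in V\setminus U$. Both $D_t\vee\neg M\vee x$ and $D_t\vee\neg M\vee\neg x$ are known after $t-1$ pairs. Choose $b\in\{1,2\}$ with $x\notin Z_b$. The $t$-th pair contains a sweep with $Z_b$, at a branch that contains $M$ and assigns only variables of $U_0\cup U$. This branch does not satisfy the clause $D_t\vee\neg M\in\mathcal K$, so the clause is known after the sweep.

Since $m\le2^{K_L-1}$ and $D_m$ is empty, $\neg M$ becomes known.

*Case $i<L$.* Put $K=K_{i+1}$ and $u=|U_{i+1}|\le wK$. We first observe the following.

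> $(*)$ Let $J\subseteq U_{i+1}$. Let $D\in\mathcal K$ miss $J$, and let its literals on $U_0\cup\dots\cup U_i$ be those of $\neg M$. If $D\vee\neg\gamma$ is known for every assignment $\gamma$ to $J$, then $D$ is known $|J|$ pairs later.

Indeed, take $x\in J$ and consider the even leaf of the next pair. Its branch does not assign $x$, and $x\notin Z_1$. For every assignment $\gamma'$ to $J\setminus\{x\}$, the clause $D\vee\neg\gamma'$ belongs to $\mathcal K$ and is not satisfied by that branch. So all these clauses are known after the sweep. Repeating the argument proves $(*)$.

The *rank* of an assignment $\alpha$ to $U_{i+1}$ is the number of literals of the seeds of level $i+1$ that it makes true. We prove by induction on $t\le u$:

> $(**)$ After $t(K+1)$ pairs, $\neg M\vee\neg\alpha$ is known for every $\alpha$ of rank at most $t$.

If $\alpha$ falsifies a seed $B$ of level $i+1$, the clause is known from the start. For $B$ is disjoint from $M\cup H$, so readiness gives $B\vee\neg M$. This covers the case $t=0$.

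Now let $\alpha$ have rank $t\geq1$ and satisfy every seed of level $i+1$. Choose one true literal from each of these seeds. Let $H'$ be the set of the $K$ chosen literals, and put $M'=\alpha\setminus H'$ and $J=\mathrm{var}(H')$. For $C\in G$ not satisfied by $M\cup H\cup\alpha$, put
$$D=C|_{M\cup H\cup\alpha}\vee\neg M\vee\neg M'.$$
This clause belongs to $\mathcal K$. After $(t-1)(K+1)$ pairs, $D\vee\neg\gamma$ is known for every assignment $\gamma$ to $J$:

- if $\gamma=H'$, it contains $C|_{M\cup H}\vee\neg M$, which is known by readiness;
- if $\gamma\ne H'$, then $M'\cup\gamma$ has rank less than $t$, and it contains the known clause $\neg M\vee\neg(M'\cup\gamma)$.

By $(*)$, all the clauses $D$ are known $K$ pairs later. At that moment the context $(M\cup M',H\cup H')$ of level $i+1$ is ready. The odd leaf of the next pair carries a copy of $T_{i+1}$ that serves it. By the lemma for level $i+1$, the clause $\neg M\vee\neg M'$ is known after this pair, and hence so is $\neg M\vee\neg\alpha$. The same $K+1$ pairs work for all $\alpha$ of rank $t$, which proves $(**)$.

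After $u(K+1)$ pairs, $\neg M\vee\neg\alpha$ is known for all $\alpha$. By $(*)$ with $D=\neg M$ and $J=U_{i+1}$, the clause $\neg M$ is known $u$ pairs later. We have used $u(K+2)\le wK(K+2)$ pairs, and by (2) that many are available. ∎

**Proposition 5.4.** *Under the assumptions of this section, there is a run from $G$ on the variables $V\cup U_0$, of size $|V|\cdot2^{O(q)}$, at the end of which the empty clause is known.*

*Proof.* Let $H$ be any assignment to $U_0$. The context $(\emptyset,H)$ of level $0$ is ready at the start, because $G$ misses $U_0$. Apply Lemma 5.3 to $T_0$. The decision trees on the sets $U_i$ have $O(2^{K_0+|U|})$ nodes altogether, and each sweep has size $O(|V|\,2^k)$. By (3), all of $K_0$, $|U|$ and $k$ are at most $q$. ∎

**Remark 5.5.** The merge is used in the last sentence of the proof of $(**)$. There may be exponentially many assignments of rank $t$ in terms of $K$. They have different assumptions and different idle variables, yet they share the same pairs and the same copy of $T_{i+1}$. This is why (2) counts only ranks, and why the number of idle variables can double from one level to the next.

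## 6. The simulation theorem

It remains to supply the idle variables $U_0$ and to place the run of Proposition 5.4 below a dead node. For both purposes we use the elimination procedure of Davis and Putnam [1960].

**Lemma 6.1 (Elimination).** *Let $F$ have a refutation over $V$ with at most $S$ lines, and let $X\subseteq V$ have $j$ elements. There is a CNF $G$ such that:*

1. *$G$ has a refutation over $V\setminus X$ with at most $(3S)^{2^j}$ lines;*
2. *$G$ contains every clause of $F$ that misses $X$;*
3. *every clause of $G$ has a tree-like resolution derivation from at most $2^j$ clauses of $F$, with all pivots in $X$.*

*Proof.* Suppose first that $X=\{x\}$. Let $G$ consist of the clauses of $F$ that miss $x$ and of all non-tautological resolvents on $x$. Then $|G|\le S^2$.

For each clause $B\vee\neg x$ of $F$, restrict the refutation by the assignment that makes $x$ and $B$ false, and add $B$ to every line. Each initial line of the result contains a clause of $G$, and the last line is $B$. Thus all the clauses $B$ are derived from $G$. Now restrict the original refutation by making $x$ true. Its initial lines are clauses of $G$ or clauses $B$.

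This refutes $G$ in at most $3S^2$ lines. Since $3\cdot3S^2=(3S)^2$, the general case follows by iteration. ∎

**Lemma 6.2 (Many Disjoint Clauses).** *For $w,S\ge2$ there is $Q=O(w^4\log S)$ with the following property. Let $F$ have width at most $w$ and a refutation over $V$ with at most $S$ lines, where $|V|\le wS$. If $F$ contains $Q$ pairwise disjoint nonempty clauses, then there is a closed run from $F$ of size $2^{O(wQ)}$.*

*Proof.* Put
$$j=K_0+1,\quad w'=w2^j,\quad S_1=(3S)^{2^j},\quad r=w'+1,\quad y=\lceil\log(w'S_1)\rceil.$$
Let $q$ be as in Section 5, and put $Q=q+(r+1)+K_0+ry$. Since $2^j=O(w\log^2w)$, we have $Q=O(w^4\log S)$.

Divide the $Q$ disjoint clauses as follows. Reserve $q$ of them for Proposition 5.4, and call $r+1$ others $E_0,\dots,E_r$. Take one variable from each remaining clause, to form disjoint sets $U_0,Y_1,\dots,Y_r$ with $|U_0|=K_0$ and $|Y_i|=y$.

For $x\in\mathrm{var}(E_0)$, let $G_x$ be given by Lemma 6.1 for $X=U_0\cup\{x\}$. Fix a derivation as in item 3 for each clause of each $G_x$. Such a derivation involves at most $w'$ variables, so $G_x$ has width at most $w'$. Together these derivations have at most $w\,S_1\,2^j\le2^y$ inferences.

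The run begins with the complete decision tree on the variables of $E_1,\dots,E_r$. At each node, the edge that falsifies the corresponding literal of $E_i$ comes first. A leaf that falsifies some $E_i$ is dead. We call the other leaves *live*.

*Learning the clauses of $G_x$.* Let $\beta$ be a leaf that falsifies $E_i$ and no other clause among $E_1,\dots,E_r$. Consider the fixed derivations that avoid the variables $\mathrm{var}(E_i)\cup Y_i$ and whose last clause is not satisfied by $\beta$. No line of such a derivation is satisfied by $\beta$: the pivots lie outside $\mathrm{var}(\beta)$, so every literal on $\mathrm{var}(\beta)$ survives to the last clause.

List the inferences of these derivations, with premises before conclusions. Attach at $\beta$ the complete decision tree on $Y_i$. At its $t$-th leaf, make the remaining literals of the $t$-th conclusion false, query the pivot, and mark that node with the conclusion. These marks meet Definition 3.2. All the new leaves are dead because $\beta$ is.

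Now let $\alpha$ be a live leaf, and let $C\in G_x$ be a clause not satisfied by $\alpha$. The $r$ sets $\mathrm{var}(E_i)\cup Y_i$ are pairwise disjoint, and the derivation of $C$ has fewer than $r$ variables. So it avoids one of them, say the $i$-th. Let $\beta$ be obtained from $\alpha$ by making $E_i$ false. Then $\beta$ precedes $\alpha$, falsifies only $E_i$ among $E_1,\dots,E_r$, and does not satisfy $C$. Hence $C$ is known when $\alpha$ is entered.

*Closing a live leaf.* Attach at $\alpha$ the complete decision tree on $\mathrm{var}(E_0)$, with its edges ordered as in the reflected Gray code. We arrange that its leaves $\tau_0,\tau_1,\dots$, viewed as full branches, begin with the one that falsifies $E_0$, and that consecutive leaves differ in exactly one variable. Thus $\tau_0$ is dead.

Suppose that $\tau_t$ is dead and is not the last leaf. Let $x$ be the variable on which it differs from $\tau_{t+1}$, and put $\pi=\tau_t\cap\tau_{t+1}$. The CNF $G=G_x|_\pi$ has a refutation over $V\setminus(U_0\cup\mathrm{var}(\tau_t))$ with at most $S_1$ lines, and it contains the $q$ reserved clauses. So it meets the assumptions of Section 5. Moreover, $C\vee\neg\pi$ is known for every $C\in G$, by the previous part of the proof.

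By Lemma 3.4 we can attach at $\tau_t$ the run of Proposition 5.4, adding $\neg\pi$ to its marks. All its leaves are dead because $\tau_t$ is. At its end $\neg\pi$ is known, so $\tau_{t+1}$ is dead. By induction, all leaves below $\alpha$ are dead.

The run is therefore closed. Its size is at most $2^{wr}\cdot O(wS)\cdot(2^y+2^w2^{O(q)})=2^{O(wQ)}$. ∎

**Theorem 6.3 (Simulation Theorem).** *Let $w,S\ge2$. Every CNF of width at most $w$ that has a resolution refutation with at most $S$ clauses has a regWRTI refutation and a pool refutation of size $S^{O(w^6)}$.*

*Proof.* Let $F$ be the subformula used by the refutation. It has at most $wS$ variables. Let $Q$ be as in Lemma 6.2. We build a decision tree from the root, proceeding as follows at a branch $\rho$.

1. If $F|_\rho$ contains the empty clause, the node is dead, and we leave it as a leaf.
2. Otherwise, if $F|_\rho$ contains $Q$ pairwise disjoint clauses, apply Lemmas 2.2 and 6.2 to it. Attach the resulting closed run by Lemma 3.4 with $E=\neg\rho$. Its leaves remain dead.
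3. Otherwise take a maximal family of pairwise disjoint clauses of $F|_\rho$. Query all its variables, of which there are fewer than $wQ$, and repeat at each new leaf.

In case 3 every clause of $F|_\rho$ contains a queried variable, so the width decreases. An unsatisfiable CNF of width $0$ contains the empty clause. Thus case 3 occurs at most $w$ times along a branch.

We obtain a closed run of size $2^{w^2Q}\cdot2^{O(wQ)}=S^{O(w^6)}$, and Lemma 3.3 concludes the proof. ∎

Buss et al. [2008] proved that regWRTI is polynomially equivalent to non-greedy DLL search with learning by unit propagation and without restarts. Here *non-greedy* means that the search may continue branching after a conflict. They also introduced regWRTL, which is regWRTI with all lemmas allowed.

**Corollary 6.4.** *On CNFs of any fixed width, resolution, pool resolution, regWRTL, regWRTI and non-greedy clause learning without restarts are polynomially equivalent in size.*

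*Proof.* In the three tree systems, every conclusion contains a premise or the resolvent of the premises, so resolution simulates them. Theorem 6.3 gives the converse, and the equivalence just quoted covers the algorithms. ∎

## 7. Related works

*Interactive realizability.* From Berardi and de'Liguoro [2010] we take the names of three notions that resemble theirs: the growing state of knowledge, the realizer as a proposal of new facts, and the merge of realizers over a shared state. Their concern is the convergence of learning in classical arithmetic, and we use none of their theorems. Our clauses never conflict, so the merge is simply a union. What has to be proved here is that a search tree can evaluate it at one node.

*Simulations after preprocessing.* These are the closest earlier results. Building on the proof trace extensions of Beame et al. [2004], Hertel et al. [2008] and Buss et al. [2008] simulate resolution without restarts after adding variables and clauses to the formula. The device of learning a derivation below a falsified clause, with idle variables providing the places, is taken from that line of work. Beame and Sabharwal [2014] obtain a simulation with preprocessing for a model closer to practical solvers, and Buss and Yolcu [2024] obtain one for regular resolution. These results apply to formulas of any width, but they refute a modified formula. Theorem 6.3 refutes the given one.

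*Candidate separations.* Regular resolution is exponentially weaker than resolution [Alekhnovich et al. 2007], and the formulas that show this were natural candidates for separating pool resolution as well. Bonet et al. [2014] and Buss and Kołodziejczyk [2014] found short refutations without restarts for them, by arguments specific to each family. Our theorem shows that no family of bounded width gives a superpolynomial separation for the systems of Definition 2.3. It does not subsume their results, which also treat wide clauses and avoid degenerate inferences.

*Width and elimination.* The recursion of Lemma 4.3 is that of Clegg et al. [1996] and Ben-Sasson and Wigderson [2001], stopped as soon as enough variables are missed. The formula of Lemma 6.1 is the one produced by Davis and Putnam [1960]. Our size bound for elimination is doubly exponential in the number of variables removed, so we apply it to only $K_0+1$ of them. Section 5 provides the other idle variables.

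## 8. Conclusions

On formulas of bounded width, restarts add at most polynomial power to clause learning, as modelled by pool resolution and regWRTI. The reason is that many learners with different assumptions can share both a state of knowledge and a node of the search. Their merge turns a constant number of idle variables into the logarithmic number that a simulation needs.

The exponent we obtain is large, and we have not tried to reduce it. Three questions remain open. The first is the case of unbounded width. The second is whether the simulation can avoid inferences in which the pivot is missing from a premise. The third concerns greedy solvers, which must backtrack at the first conflict and so cannot work below a dead node.
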